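# Metric convergence of random planar maps to Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that spanning-tree-weighted planar maps, bipolar-oriented planar maps, and mated-CRT maps with any parameter $\gamma\in(0,2)$ converge to Liouville quantum gravity (LQG) as metric measure spaces. The proof rests on a rigidity theorem: a local pseudometric dominated by the LQG metric is a constant multiple of it.

## 1. Introduction

The $\gamma$-LQG metric was constructed in [DDDF, GM2], using the local metrics of Gwynne and Miller [GM1]. Its main motivation is the conjecture that it is the scaling limit of graph distances on random planar maps [GM2, Conjecture 1.7]. Write $d_\gamma$ for its Hausdorff dimension and $\theta=1/d_\gamma$.

**Previous results.** For uniform maps, where $\gamma=\sqrt{8/3}$, the conjecture follows from work of Le Gall, Miermont and Miller–Sheffield [LG, Mi, MS1]. For the maps considered here, the best results I know on graph distance identify exponents.

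- Distances are comparable to mated-CRT distances up to polylogarithmic factors [GHS].
- Balls of radius $r$ have volume $r^{d_\gamma+o(1)}$ [DG1, Theorem 1.6].
- The spanning-tree-weighted map with $n$ edges has diameter $n^{\theta+o(1)}$ [GP].

Subsequential limits are known for the related Liouville graph distance [DD]. There are also scaling limit theorems for conformal embeddings [GMS1, T1, T2] and for directed distances [T3]. To my knowledge, convergence of the graph distance was open for all the maps below.

### Sewn graphs

A *tile* consists of a finite connected graph with nonnegative edge lengths, an entrance vertex, an exit vertex, and a continuous path $[0,1]\to\mathbb R^2$ starting at $0$. Take i.i.d. tiles indexed by $\mathbb Z$. Concatenate their paths into $W=(W^L,W^R)$, with $W_0=0$ and tile $i$ occupying $[i,i+1]$.

Tiles $i<j$ are in *$L$-contact* if the minima of $W^L$ on $[i,i+1]$ and on $[j,j+1]$ are both less than $m=\min_{[i+1,j]}W^L$. The *depths* of the contact are $W^L_{i+1}-m$ and $W^L_j-m$. Define $R$-contacts likewise.

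The *sewn graph* is the disjoint union of the tiles with two kinds of extra edges.

- An edge of length $0$ joins the exit of each tile to the entrance of the next.
- Each contact adds a nonempty set of edges, of lengths in $[0,1]$, between its two tiles. This set is a fixed measurable function of the side ($L$ or $R$), the two tiles and the depths.

Let $d(i,j)$ be the distance between the entrances of tiles $i$ and $j$. Let $Y_n$ be the diameter of the subgraph spanned by tiles $0,\dots,n-1$. Consider these hypotheses.

- **(H1)** $W_1$ is centred with correlation $-\cos(\pi\gamma^2/4)$. It is Gaussian, or its support generates the group $\mathbb Z^2$. Also $\mathbb E\sup_{[0,1]}|W|^2<\infty$.
- **(H2)** $\mathbb EY_1^q<\infty$ for some $q>d_\gamma$.
- **(H3)** $\limsup_n\log\mathbb EY_n/\log n\ge\theta$.

Let $(h,\eta)$ be a $\gamma$-quantum cone with an independent space-filling SLE$_{16/\gamma^2}$ parametrized by quantum area. Let $D=D_h$ be its metric and $Z=(L,R)$ its boundary length Brownian motion. Let $W^n$ be the diffusive rescaling of $W$ that converges in law to $Z$.

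**Theorem 1.** *Consider a sewn graph satisfying (H1)–(H3) with $\gamma\le\sqrt2$, or the mated-CRT map with any $\gamma\in(0,2)$. There is a sequence $a_n$, regularly varying of index $\theta$, such that*
$$\big(W^n,\ a_n^{-1}d(\lfloor n\cdot\rfloor,\lfloor n\cdot\rfloor)\big)\longrightarrow\big(Z,\ D(\eta(\cdot),\eta(\cdot))\big)$$
*in law, locally uniformly. With distances divided by $a_n$ and mass $1/n$ per tile, the graph converges to the $\gamma$-quantum cone in the pointed local Gromov–Hausdorff–Prokhorov topology.*

*This applies to the infinite spanning-tree-weighted map ($\gamma=\sqrt2$) and to the uniform infinite bipolar-oriented map ($\gamma=\sqrt{4/3}$).*

**Theorem 2.** *Consider the spanning-tree-weighted map with $n$ edges, or the uniform bipolar-oriented map with $n$ edges and fixed boundary lengths. With rescaled graph distance and the uniform measure on vertices, it converges in law in the Gromov–Hausdorff–Prokhorov topology to the unit-area $\gamma$-quantum sphere, where $\gamma=\sqrt2$ or $\sqrt{4/3}$ respectively.*

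I do not prove that $a_n$ is asymptotic to a pure power. I also do not treat FK-weighted maps, whose walks have dependent steps.

### The examples are sewn graphs

In each case we contract edges of length $0$.

*Mated-CRT map.* The path is Brownian. A tile is one vertex, with entrance and exit attached at distance $1/2$. A contact joins the two central vertices by a unit edge.

*Spanning trees* (Mullin's bijection; see [GHS]). Here $W$ is simple random walk. An $L$-step is a unit edge, and an $L$-contact identifies the two traversals of a tree edge. An $R$-step is a single vertex, and an $R$-contact adds a unit edge.

*Bipolar orientations* [KMSW]. The step $(1,-1)$ is a unit edge. The step $(-i,j)$ is a face with $i+1$ west edges and $j+1$ east edges. During it, $W^L$ falls by $i+1$ and then rises by $1$, while $W^R$ rises by $j$. Each unit of height in a contact identifies two edges. This is the sewing procedure of [KMSW].

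Hypotheses (H1) and (H2) are immediate. The first $n$ tiles contain order $n$ distinct vertices, all within distance $Y_n$ of the root, so the ball volume exponent gives (H3).

### Method

We show that subsequential limits of the graph distance are local, and that local limits dominated by $D$ are multiples of $D$. A bootstrap over scales then supplies both tightness and domination.

Chaining circles comes from [GM1]. Optimal Lipschitz constants, and Cameron–Martin shifts that force geodesics through shortcuts, come from [GM2, DG3]. Comparing an approximation with the limit metric at many scales appears in [DG2]. Those works use Weyl scaling for both metrics. Graph distances have no such property, so we only ever force $D$-geodesics.

## 2. Continuum input

Put $Q=2/\gamma+\gamma/2>2$. Write $D_U$ for the internal metric of $D$ on $U$, and $o=\eta(0)$. We use the following known facts.

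**(F1) The metric** [GM2, DFGPS, MQ]. $D$ is a proper geodesic metric that induces the Euclidean topology and is locally Hölder continuous. The metric $D_U$ is determined by $h|_U$. Adding a continuous $f$ to $h$ multiplies the length element by $e^{\gamma\theta f}$. The metric is covariant under $h\mapsto h(r\cdot+z)+Q\log r$. The geodesic between two fixed points is a.s. unique.

**(F2) Mating of trees** [DMS, GHM]. $Z$ determines the decorated surface. Adding a constant to $h$ preserves the law of this surface. Write $s\approx_Lt$ if $L_s=L_t=\min_{[s,t]}L$, and likewise for $R$. Then $\eta(s)=\eta(t)$ exactly when $s$ and $t$ are joined by a finite chain of these relations. The fibres of $\eta$ have size bounded in terms of $\gamma$, and $\eta(t)\to\infty$ as $|t|\to\infty$. For $\gamma\le\sqrt2$, $\eta([0,1])$ is a closed topological disc.

**(F3) Locality** [MS2; GMS2, §2]. The unparametrized curve is generated by an independent whole-plane Gaussian free field (GFF) $\hat h$, defined modulo $2\pi\chi$ with $\chi=2/\gamma-\gamma/2$. Put $\omega=(h,\hat h)$. The restriction of $\omega$ to any neighbourhood of $\overline U$ determines $\eta$ and the increments of $Z$ on each component of $\eta^{-1}(U)$, up to a time translation of that component.

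We embed the cone by applying an independent random map $z\mapsto rz+z_0$ to its circle-average embedding, where $(r,z_0)$ has a positive density.

Let $\mathbb M$ be the infinite law of $\omega$ under which $h$ is a whole-plane GFF and
$$X=-\gamma h_1(0)/\log2$$
has Lebesgue distribution. Here $h_r(z)$ denotes the circle average. The measure $\mathbb M$ is invariant under translation and scaling. Call $\lfloor X\rfloor$ the *level*. Let $\mathbb M_k$ be the restriction of $\mathbb M$ to level $k$, which is a probability measure.

A bounded open set $U$ is *admissible* if $o\notin\overline U$.

**(F4)** On the event that $U$ is admissible, the law of $\omega|_U$ is equivalent to its law under $\mathbb M$.

Indeed, in the unit disc of the circle-average embedding, the cone is a GFF plus a logarithmic singularity at $o$. By scale invariance the same holds, up to a constant, in arbitrarily large discs.

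## 3. Local pseudometrics

A *local pseudometric* is a random family $(\rho_U)$, indexed by admissible sets and coupled with the cone, with the following properties.

- **(P1)** $\rho_U$ is a continuous pseudometric on each component of $U$, and $\rho_U=\inf_{V\Subset U}\rho_V$.
- **(P2)** If $\lambda>\rho_U(z,w)$, there are paths $P_n:[0,1]\to U$ from $z$ to $w$, lying in one compact subset of $U$, with the following property. If, along a subsequence, $P_n[s_n,t_n]$ stays in a compact subset of $V$ and its endpoints tend to $u,v$, then $\rho_V(u,v)\le\lambda\liminf(t_n-s_n)$.
- **(P3)** Given $\omega$, the families $(\rho_V)_{V\subset U}$ for admissible sets $U$ with disjoint closures are independent. The conditional law of each is a function of $\omega$ restricted to any neighbourhood of $\overline U$.
- **(P4)** The random embedding map is independent of the surface decorated by $\eta$ and $\rho$.

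We assume no Weyl scaling, no scale invariance, and no measurability with respect to $\omega$.

By (F4) and (P4), the conditional laws in (P3), which we call *kernels*, are defined $\mathbb M$-a.e. They are consistent, and covariant under translation and scaling. Under $\mathbb M$, probabilities involving $\rho$ are computed with these kernels.

**Theorem 3 (rigidity).** *Suppose a local pseudometric satisfies $\rho_U\le CD_U$ for all $U$, with $C$ deterministic. Then there is a deterministic $c\ge0$ such that a.s. $cD\le\rho_U\le cD_U$ for all $U$.*

### Good annuli

Let $B_r=B_r(0)$ and $\Gamma=\partial B_8$. Define
$$A=\{1<|z|<10\},\qquad A^+=\{0.9<|z|<11\},\qquad A'=\{7<|z|<9\},$$
$$\ell=D(\partial B_7,\Gamma)\wedge D(\partial B_9,\partial B_{10}),\qquad\Delta=\operatorname{diam}(\Gamma;D_{A'}).$$

A *crossing* is a triple $(\Pi,u,v)$, where $\Pi$ is one of the four rotations of $[3,4]\times[-4,4]$ by right angles and $u,v$ lie on its opposite long sides. Put $\rho_\Pi=\sup_{V\supset\Pi}\rho_V$. Every path from $B_1$ to $\Gamma$ has a subpath inside some $\Pi$ that joins its long sides.

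An *annulus event* is an event depending on $\omega|_{A^+}$ and $(\rho_V)_{V\subset A}$.

The squares of *generation* $j$ are those of the grid of mesh $r_j=100^{-j}$. A square with centre $z$ has its own copies of all these objects, and its own level, through the coordinate change $x\mapsto z+r_jx$.

**Lemma 4.** *There are $w_0\in\mathbb N$ and $\delta_0,c_0,C_0>0$, depending only on $\gamma$, with the following property. Let $S\subset\mathbb N$. For each $k$ within $w_0$ of $S$, let $E_k$ be an annulus event with $\mathbb M_k(E_k^c)\le\delta_0$. Call a square good if its level $k$ is within $w_0$ of $S$ and $E_k$ holds for it.*

*Let $K$ be compact, and suppose $|S\cap[1,N]|\ge N/3$. Under any fixed $\mathbb M_{k_0}$, with probability $1-O(e^{-c_0N})$, every point of $K$ lies in at least $c_0N$ good squares with generation in $[c_0N,C_0N]$ and level in $[0,2N]$.*

The proof bounds the conditional failure probability by a function of $\omega$ near $K$. By (F4), the conclusion therefore also holds for the cone on $\{o\notin K\}$, with probability tending to one.

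*Proof.* Put $J=C_0N$. There are $O(r_J^{-2})$ nested chains of squares of generations $0,\dots,J$ that meet $K$. For a chain with centres $z_j$, set
$$X_j=-\gamma\,(h_{r_j}(z_j)+Q\log r_j)/\log2.$$
The discs $B_{r_j}(z_j)$ are nested, so $X_j$ has i.i.d. Gaussian increments. Since $Q>2$, a union bound shows that for large $C_0,C_1$, with exponentially high probability, every chain satisfies
$$|X_0|\le N/10,\qquad X_J>N,\qquad\sum_j(X_j-X_{j-1})^2\le C_1N.\tag{1}$$

Such a walk crosses at least $N/5$ elements of $S\cap(N/10,N]$. For large $w_0$, steps larger than $w_0-1$ cross at most $N/10$ integers in total. So at least $N/(10w_0)$ indices have level within $w_0$ of $S\cap(N/10,N]$. Take $c_0\le1/(40w_0)$ and discard the indices below $c_0N$. It remains to show that fewer than $m=\lceil c_0N\rceil$ of the others fail.

Fix a chain, $m$ indices, and their levels. Under (1) there are $e^{O(N)}$ choices. The set $A^+$ of generation $j$ lies in
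$$\hat A_j=\{0.15r_j<|z-z_J|<12r_j\}.$$
Let $\Omega_j$ be $\omega|_{\hat A_j}$ modulo additive constants.

The circle-average increments across the gaps between these concentric annuli are nondegenerate Gaussians independent of $(\Omega_j)$. Hence under $\mathbb M$, given $(\Omega_j)$, the additive constants of the two fields at our $m$ indices have joint density at most $C^m$. Since $\mathbb M_{k_0}\le\mathbb M$, the probability that the levels are as prescribed and all $m$ events fail is at most
$$C^m\,\mathbb E\prod_j\psi_j(\Omega_j),\qquad\text{where }0\le\psi_j\le1,\quad\mathbb E\psi_j\le\delta_0.$$
Here $\psi_j$ is the failure probability averaged over the constants, and we used (P3).

For mean-zero test functions $\phi_j$ supported in $\hat A_j$, Sobolev extension gives
$$|(g,\phi_j)|\le C\operatorname{Var}(h,\phi_j)^{1/2}\|\nabla g\|_{L^2(\hat A_j)}.$$
By duality and Cauchy–Schwarz, $\operatorname{Var}\sum_j(h,\phi_j)\le q_0\sum_j\operatorname{Var}(h,\phi_j)$ for a universal $q_0$. The same holds for $\hat h$.

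Under this covariance bound, the Gaussian Hölder inequality [CDP, Theorem 1] gives $\mathbb E\prod\psi_j\le\prod\|\psi_j\|_{q_0}\le\delta_0^{m/q_0}$. (It passes from vectors to fields by martingale convergence.) For small $\delta_0$, this beats the $e^{O(N)}$ choices. ∎

Call $S\subset\mathbb N$ *thick* if its upper density is at least $1/2$. Every set or its complement is thick. Call an annulus event *likely at level $k$* if it fails with $\mathbb M_{k'}$-probability at most $\delta_0$ whenever $|k'-k|\le w_0$.

To *zoom by $k$* is to add $\gamma^{-1}k\log2$ to $h$, multiply $\rho$ by $2^{k\theta}$, and embed the resulting cone afresh. By (F4), we can fix $\delta_1\in(0,\mathbb P(o\notin\overline B_{11}))$ such that:

**(Z)** An event is likely at level $k$ if, after zooming by $k$, the probability that it fails and $o\notin\overline B_{11}$ is at most $\delta_1$.

### Chains of circles

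Let a path $P$ be covered by finitely many squares of side at most $r$. Choose a square containing its starting point, follow $P$ until it hits that square's circle $\Gamma$, and repeat until $P$ ends.

The open discs bounded by the chosen circles have connected union. Two intersecting discs, neither containing the other, have intersecting boundaries. So the circles of the maximal discs form a connected set that passes within $16r$ of both ends of $P$. Every step but the last has $D$-length at least the $\ell$ of its square, and crosses one of its rectangles.

**Lemma 5.**

*(a) If $\{\operatorname{diam}(\Gamma;\rho_A)\le C\ell\}$ is likely at a thick set of levels, then $\rho_U\le CD_U$ for all $U$.*

*(b) Suppose $\rho_U\ge cD$ for all $U$, where $c\ge0$. Let $\kappa>0$. If the event*
$$\{\rho_\Pi(u,v)\ge cD_A(u,v)+\kappa\Delta\text{ for all crossings}\}$$
*is likely at a thick set of levels, then $\rho_U\ge(c+\kappa)D$ for all $U$.*

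*Proof.* By Lemma 4, a.s. every compact set avoiding $o$ has finite covers by arbitrarily small good squares.

(a) Apply the chain construction to a path $P$ in $U$. The $\rho_U$-diameters of the circles sum to at most $C\operatorname{len}(P;D)+o(1)$. Conclude by continuity of $\rho_U$.

(b) Fix a cover, and apply the construction to the paths $P_n$ of (P2). In the limit, each completed step costs at least $\kappa\min\Delta>0$, so the number of steps stays bounded. Pass to a subsequence on which the squares and rectangles are fixed and the endpoints of the crossings converge.

Use the event on the crossings, and $\rho_U\ge cD$ on the pieces between them. This gives
$$\lambda\ge cD(z,w)+\kappa\sum_i\Delta_i\ge(c+\kappa)D(z,w)-o(1),$$
where the error vanishes as the squares shrink. ∎

## 4. Proof of Theorem 3

Let $c_*\le C_*$ be the best deterministic constants with $c_*D\le\rho_U\le C_*D_U$. Suppose $c_*<c_1<C_*$. Call $k$ a *shortcut level* if
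$$\mathbb M_k\big(\rho_\Pi(u,v)<c_1D_A(u,v)\text{ for some crossing}\big)>\delta_0/2.$$

For small $\kappa$, with probability at least $1-\delta_0/2$, all crossings satisfy $(c_1-c_*)D_A(u,v)\ge\kappa\Delta$. If the levels farther than $w_0$ from all shortcut levels formed a thick set, Lemma 5(b) would improve $c_*$. Therefore
$$\text{the levels within }w_0\text{ of a shortcut level form a thick set.}\tag{2}$$

We use this to improve $C_*$. Fix $\varepsilon\le1/10$ so small that
$$c_2:=\frac{c_1+6C_*\varepsilon}{1-4\varepsilon}<C_*.$$
Geodesics are parametrized by $D$-length. A geodesic segment $P[s,t]$ is *favourable* for a square if it lies in that square's disc $B=B_{10}$ and, given $\omega$,
$$\rho_B(P(s),P(t))\le c_2(t-s)$$
with probability at least $p$. The constant $p>0$ is chosen in the next lemma.

For a set $\Pi$, let $\Pi^s$ denote its open $s$-neighbourhood.

**Lemma 6 (forcing).** *There are $p,k_1,H$ and a finite set $F\subset C_c^\infty(A)$ with the following property. Let $k$ be a shortcut level and $k_1\le k-k'\le k_1+4w_0$. Sample $\omega$ from $\mathbb M_{k'}$. For a suitable $\Pi$, obtain $\omega'$ by resampling both fields in $\Pi^{1/2}$ given the outside.*

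*There is an event $\mathcal S$, depending on $(\omega,\omega')|_{A^+}$, such that $\mathbb P(\mathcal S\mid\omega)\ge1/H$ with probability at least $1-\delta_0$. On $\mathcal S$:*

1. *$\|\omega'-\omega\|_{H^{-1}}\le H$, and $|(h',f)_\nabla|\le H$ for all $f\in F$.*
2. *Suppose $a,b\notin B_{10}$ and their $D_h$-geodesic spends time $\tau>0$ in $B_1$. Then for some $f\in F$, the configuration $(h'+f,\hat h')$ has smaller distance from $a$ to $b$, and its geodesic has a favourable segment in $B_{10}$ of length at least $\tau/H$.*

*Proof.* Measure all lengths in units of $2^{-k\theta}$.

**Step 1: the inner configuration.** Let $m$ be the $D_{\Pi^{1/4}}$-distance between the long sides of $\Pi$. Choose $\sigma<1/100$, then $\sigma_1<\sigma/10$, then $M_0$, so that with $\mathbb M_k$-probability at least $1-\delta_0/4$ every $\Pi$ satisfies:

- points of $\Pi^{1/8}$ within $4\sigma$ of each other are within $\varepsilon m$ for $D_{\Pi^{1/4}}$;
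- points of $\Pi^{\sigma/4}$ within $3\sigma_1$ of each other are within $\varepsilon m$ for $D_{\Pi^{\sigma/2}}$;
- $m\ge1/M_0$ and $\operatorname{diam}(\Pi^{\sigma/4};D_{\Pi^{\sigma/2}})\le M_0$.

These choices do not depend on $k$.

Apply the pigeonhole principle to a $\sigma_1$-net of the long sides. We obtain $p>0$ independent of $k$, a crossing $(\Pi,u,v)$ from the net, and an event $E$ depending on $\omega|_{\Pi^{1/4}}$ with $\mathbb M_k(E)\ge p$. On $E$ the three bounds hold for $\Pi$, and with conditional probability at least $p$ there are $\tilde u,\tilde v\in\Pi$ within $\sigma_1$ of $u,v$ such that
$$\rho_V(\tilde u,\tilde v)\le c_1(1+2\varepsilon)\lambda,\qquad V=\Pi^{\sigma_1/2},\quad\lambda=D_{\Pi^{1/4}}(u,v).\tag{3}$$
Note that $m\le\lambda\le M_0$.

In Steps 2–4, assume that $\omega'\in E$ and $\ell\ge10M_0$. The numbers $m,\lambda$ refer to $h'$, while $D,\ell,\Delta$ refer to $h$.

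**Step 2: walls.** Choose a dyadic $\sigma'<\sigma$ such that points of $\{7.5\le|z|\le8\}$ within $4\sigma'$ of each other are within $\ell/10$ for $D_{A'}$. Divide $\Gamma$ into closed arcs of length at most $\sigma'$.

Let $x,y$ be the first and last points of the $D$-geodesic on $\Gamma$. Then $D(x,y)\ge2\ell$, so they lie in disjoint arcs. Let $u',v'$ lie at distance $2\sigma_1$ from $u,v$ along the outward normals of $\Pi$.

Join the arc of $x$ to $u'$, and the arc of $y$ to $v'$, by disjoint paths in $\{2.4<|z|\le8\}$. Take the paths radial in $\{|z|\ge8-2\sigma'\}$ and normal to $\Pi$ in $\overline{\Pi^{2\sigma}}$. This is possible because $B_8\setminus\Pi$ is an annulus. Call the resulting sets, arcs included, $\Sigma_1$ and $\Sigma_2$.

Let $g\ge0$ be smooth, supported in $\{1<|z|<8\}\setminus\Pi^{\sigma/2}$, and equal to a large constant on the *wall*
$$\{2\le|z|\le8-\sigma'\}\setminus\Pi^\sigma.$$
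Write $D^g=D_{h'+g}$. Choose the constant so that every path in the wall of diameter at least $\frac12(\sigma'\wedge\operatorname{dist}(\Sigma_1,\Sigma_2))$ has $D^g$-length at least $\Delta+\ell$.

A path from $\Sigma_1$ to $\Sigma_2$ of $D^g$-length less than $\lambda$ must then stay in $\{|z|\ge8-2\sigma'\}$ or in $\overline{\Pi^{2\sigma}}$. In the first case its length is at least $D(x,y)-\ell/5>\lambda$. In the second it is at least $\lambda-2\varepsilon m$. Hence
$$D^g(\Sigma_1,\Sigma_2)\ge(1-2\varepsilon)\lambda.\tag{4}$$

Moreover, for $e\in\{a,b\}$,
$$D^g(e,\Sigma_1)\ge D(e,x)-\tfrac\ell{10},\qquad D^g(e,\Sigma_2)\ge D(e,y)-\tfrac\ell{10},\qquad D^g(a,b)\ge D(a,b).\tag{5}$$
For paths staying in $\{|z|\ge8-2\sigma'\}$, this holds because $h'=h$ there and $g\ge0$. Any other path pays at least $\Delta$ after reaching $\Gamma$, which is enough to move between any two points of $\Gamma$.

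**Step 3: channels.** Take thin neighbourhoods $O_i\Subset A\cap B_9$ of $\Sigma_i$, whose closures are disjoint and avoid $\overline{\Pi^{\sigma_1}}$. Choose them so that all of $\overline O_i$ is within $D^g$-distance $\varepsilon\lambda$ of $\Sigma_i$.

Obtain $f$ by subtracting from $g$ a large multiple of a nonnegative bump that is supported in $O_1\cup O_2$ and equals one near $\Sigma_1\cup\Sigma_2$. Write $D''=D_{h'+f}$. With thin enough $O_i$ and a large enough multiple, each $\overline O_i$ has $D''_B$-diameter at most $\varepsilon\lambda$.

The route $a,x,u',v',y,b$ gives
$$D''(a,b)\le D(a,x)+D(y,b)+2\varepsilon\lambda+M_0<D(a,b)-\ell.$$
By (5), a path from $a$ to $b$ that misses $\overline O_1$ or $\overline O_2$ has $D''$-length at least $D(a,b)-\ell/5-2\varepsilon\lambda$. So the $D''$-geodesic meets both sets.

Take a segment $[s,t]$ of it that joins the two sets and avoids them in between. By (4),
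$$(1-4\varepsilon)\lambda\le t-s\le2\varepsilon\lambda+M_0<\ell.$$
In particular, the segment stays in $B_{10}$.

**Step 4: the segment is favourable.** Since $f=0$ on $\Pi^{\sigma_1}$, adding $f$ does not change the kernel of $\rho_V$. On the event (3), the endpoints of the segment are within $D''_B$-distance $2\varepsilon\lambda$ of $\tilde u$ and $\tilde v$. Their $\rho_B$-distance is therefore at most $(c_1+6C_*\varepsilon)\lambda\le c_2(t-s)$. Also $\tau\le\Delta$ and $t-s\ge1/(2M_0)$.

**Step 5: probabilities.** Choose $k_1$ so that $\ell\ge10M_0$ with probability at least $1-\delta_0/2$. After a constant is added to bring level $k$ to $0$, the pair $(\omega,\omega')$ has one of finitely many laws.

Given $\omega$, the law of $\omega'|_{\Pi^{1/4}}$ is equivalent to its law under $\mathbb M_k$. So the infimum of $\mathbb P(\omega'\in E\mid\omega)$, over all events $E$ on $\Pi^{1/4}$ with $\mathbb M_k(E)\ge p$, is a.s. positive.

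Steps 2–3 use only the three bounds of Step 1. They produce one function for each ordered pair of disjoint arcs. These functions can be chosen measurably from $(h,h')|_{A^+}$ within a fixed countable family.

Let $\mathcal S$ be the event that $\omega'\in E$, $\ell\ge10M_0$, $2M_0\Delta\le H$, all these functions lie in $F$, and the bounds in item 1 hold. Taking $F$ and then $H$ large proves the lemma. ∎

### Almost every point of a geodesic is covered

Fix $a\ne b$ and $r>0$, and let $P$ be the geodesic from $a$ to $b$. We claim that, $\mathbb M$-a.e., almost every time is interior to a favourable segment for a square of side at most $r$.

Fix a test function $\psi$ of integral one and a number $H'$. Let $\nu$ be the image of $\mathbb M(d\omega)\,dt$ under $(\omega,t)\mapsto(\omega,P(t))$, restricted to $\{|(h,\psi)|<H',\ D(a,b)\le H'\}$. With the $H^{-1}_{\rm loc}$ topology on fields, $\nu$ is a finite measure on a Polish space.

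If the claim fails, then for some $H'$ there is a compact set $\mathcal K$ of uncovered pairs $(\omega,z)$ with $\nu(\mathcal K)>0$. We may assume that its elements satisfy both restrictions and have $z\ne a,b$.

Apply Lemma 4 to the thick set in (2), shifted down by $k_1+2w_0$, with the events $\{\mathbb P(\mathcal S\mid\omega)\ge1/H\}$. Let $G_j$ be the event that the generation-$j$ square containing $z$ is good. Summing over generations gives
$$\limsup_j\nu(\mathcal K\cap G_j)>0.\tag{6}$$

Let $\mathcal O$ be any open neighbourhood of $\mathcal K$. In a square of generation $j$, the operation of Lemma 6 moves $\omega$ by $O(r_j)$ in $H^{-1}$. The new favourable segment lies within $O(r_j)$ of the square. So for large $j$, if we start from a pair in $\mathcal K$, every interior point of the new segment gives a pair in $\mathcal O\setminus\mathcal K$ that still satisfies both restrictions.

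Let $m_\square(\omega)$ be the amount of time for which $P(t)$ is in the disc $B_{10}$ of $\square$ and $(\omega,P(t))\in\mathcal O\setminus\mathcal K$. Set it to zero if a restriction fails. Let $f_\square$ be $f$ transported to $\square$. Resampling preserves $\mathbb M$, and there are four rectangles, so
$$\nu(\mathcal K\cap G_j)\le4H^2\sum_\square\sum_{f\in F}\int\mathbf 1_{\{|(h,f_\square)_\nabla|\le H\}}\,m_\square(h+f_\square,\hat h)\,d\mathbb M\le C\,\nu(\mathcal O\setminus\mathcal K).$$
The second inequality uses the Cameron–Martin formula, scale invariance of the Dirichlet norm, and bounded overlap of the discs. The constant $C$ depends on neither $j$ nor $\mathcal O$. Shrinking $\mathcal O$ to $\mathcal K$ contradicts (6), and proves the claim.

### Conclusion

Return to the cone. Let $U$ be admissible, and let $a,b\in U$ be rational with $D(a,b)<D(a,\partial U)$. By (F4), the claim applies to their geodesic.

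A finite family of intervals has a disjoint subfamily covering at least half of its union. So, given $\omega$, we can choose finitely many disjoint favourable segments, for squares of side at most $r$, with total length at least $D(a,b)/3$.

Consider the total length of those segments on which the inequality $\rho_B\le c_2(t-s)$ actually holds. Its conditional mean is at least $pD(a,b)/3$. By (P3), its conditional variance is at most the area of $\{(s,t):|P(s)-P(t)|\le40r\}$, which tends to $0$ with $r$.

Using $\rho_U\le C_*D_U$ on the rest of $P$, we get
$$\rho_U(a,b)\le\big(C_*-p(C_*-c_2)/3\big)D(a,b).$$
By continuity and subdivision of paths, the same constant bounds $\rho_U/D_U$. This contradicts the definition of $C_*$. ∎

## 5. Limits of sewn graphs are local

Fix a sequence of $n$'s and numbers $b_n\to\infty$. Let $T$ be a finite union of compact intervals, and let $I,I'\subset T$ be intervals. Work in the subgraph spanned by the tiles indexed by $nT$, with lengths divided by $b_n$. Let $X_n(I,I';T)$ be the distance between the tile sets $nI$ and $nI'$, and let $Y_n(I;T)$ be the diameter of $nI$.

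Pass to a subsequence on which these $[0,\infty]$-valued variables, for all rational data, converge in law jointly with $W^n$. By Skorokhod's theorem, assume a.s. convergence, to $X,Y,Z$. Sample $\omega$ given $Z$, conditionally independently of everything else. Consider the condition:

**(E)** The functions $d_n=b_n^{-1}d(\lfloor n\cdot\rfloor,\lfloor n\cdot\rfloor)$ are asymptotically equicontinuous in probability on compact sets. Also, a.s., for every admissible $U$ and $t\in\eta^{-1}(U)$, the infimum of $Y(I;T)$ over $t\in\operatorname{int}I$ and $I\subset T\subset\eta^{-1}(U)$ is zero.

Under (E) we may also assume $d_n\to d_\infty$ locally uniformly. Define
$$\rho_U(\eta(s),\eta(t))=\lim_{I\downarrow s,\ I'\downarrow t}\ \inf_{T\subset\eta^{-1}(U)}X(I,I';T).$$

**Proposition 7.** *Under (H1) and (E), $\rho$ is a local pseudometric. If $cD\le\rho_U\le cD_U$ for all $U$, then $d_\infty=cD(\eta(\cdot),\eta(\cdot))$.*

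*Proof.* By (E), the formula defines a continuous pseudometric on times. If $s\approx_Lt$ are consecutive in their class, an excursion of $W^n$ above a slightly higher generic level gives a contact near $(s,t)$. The same holds for $R$. By (F2), the pseudometric descends to $U$. This gives (P1), and (P4) is clear.

Conversely, limits of contacts are $\approx_L$- or $\approx_R$-related. So the image of a graph path under $i\mapsto\eta(i/n)$ has vanishing steps on bounded sets. Interpolating near-optimal paths, and parametrizing them approximately by graph length, gives (P2).

For the last assertion, $d_\infty\le cD$ follows from $d_\infty\le\rho_U$ and continuity. For the reverse inequality, take a graph geodesic and delete the part between its first and last visits to a small disc about $o$. Stop the remaining pieces if they leave a large disc. Apply $\rho_U\ge cD$ to these pieces, then shrink the small disc and enlarge the large one.

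It remains to prove (P3).

**Charts.** A *chart* consists of disjoint compact time intervals, called *strands*, together with finitely many triples $(I,I',T)$ and finitely many *rules* inside the strands. An $L$-rule is an ordered list of disjoint intervals $J_1,\dots,J_p$, each with a subinterval called its *core*. It *proposes* those contacts between tiles in its cores, with their depths, that result from computing minima of $W^L$ on $J_1,\dots,J_p$ alone, in that order. Define $R$-rules likewise.

The chart is *valid* if the following hold for $L$, and also for $R$.

- The intervals of each rule are in increasing order, and the maximum of $L$ on its cores is less than the minimum of $L$ on the gaps between its intervals.
- Each pair $s\approx_Lt$ in the sets $T$, including $s=t$, is interior to the union of the cores of a single rule.

Validity is an open condition. For a valid chart and large $n$, the proposed contacts between tiles of $nT$ are exactly the true ones, with the true depths.

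**Kernels for charts.** The *code* of a chart records the lengths of its strands, the positions of all endpoints within their strands, and the path on each strand, including its starting height. It does not record where the strands lie in time.

Generate discrete codes with independent tiles and with rescaled counting measure on lengths, positions and starting heights. In the Gaussian case, use Lebesgue measure on heights. These measures $\pi_n$ converge to a product $\pi$ of Lebesgue and Wiener measures.

Compute the variables $X_n(I,I';T)$ using the proposed contacts. Along a further subsequence, for each of the countably many combinatorial types of chart, their joint measure with the code converges to $\pi\otimes\Phi$ for some probability kernel $\Phi$. Proposals are unchanged by height shifts that preserve the relevant height differences within each rule. So $\Phi$ depends on the heights only through these differences.

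Now take several charts whose strands are disjoint and avoid $0$, and integrate over all their endpoints. In the actual model, the density of the codes with respect to the product of the $\pi_n$ is the product of the walk's rescaled transition probabilities across the gaps between strands. By the local central limit theorem, this density converges locally uniformly to its Brownian counterpart. For a periodic walk, first average each gap length over a period; the proposed distances do not depend on gap lengths.

We may add strands carrying no data, in order to test against finitely many further values of $Z$. It follows that, for Lebesgue-a.e. choice of endpoints, the limiting variables of valid charts are independent given $Z$, with laws $\Phi(\text{code})$. These variables are determined by those with rational data: $X$ is monotone in each endpoint, hence continuous at a.e. choice of endpoints.

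**Charts can be chosen locally.** We first show that the data in (F3) determine $\approx_L$ on $\eta^{-1}(U)$, together with the order in each class.

Consider the pairs $(s,t)$ such that $\{s,t\}$ is an entire fibre of $\eta$ and $L>L_s$ immediately after $s$. These pairs are locally recognizable. They satisfy $s<t$ and $s\approx_Lt$, because the first return of $L$ to $L_s$ lies in the fibre.

Every consecutive pair in an $L$-class is a limit of such pairs. Indeed, for a rational time and a.e. level, the ends of the excursion of $L$ above that level straddling that time form an entire fibre. To see this, note that neither end is a two-sided local minimum of $L$ or a one-sided local minimum of $R$. This follows from the Markov property outside the excursion, and from scaling and Blumenthal's law for its Bessel germs inside. The same argument applies to $\approx_R$.

Given triples with $T\subset\eta^{-1}(U)$, choose strands in $\eta^{-1}(U)$ containing all fibres that meet the sets $T$. Put small intervals $J_i$ around the points of each class that meets them. The relative heights of these intervals are known locally, since the points of a class have equal height. The minimum on the gap between $J_i$ and $J_{i+1}$ is also known locally: it is the greatest height of a related pair in $J_i\times J_{i+1}$.

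Small enough cores therefore satisfy the first validity condition. By compactness, finitely many rules satisfy the second. Finally, perturb all endpoints by small independent uniform amounts, so that the a.e. statement above applies.

Thus valid charts, and their laws $\Phi(\text{code})$, can be produced from $\omega$ near $\overline U$ and independent randomness. The values $\rho_V(z,w)$, for $V\subset U$ and rational $z,w$, are limits of the variables of such charts. Disjoint sets $U$ give disjoint strands. This proves (P3). ∎

## 6. A priori estimates

From now on $n=2^j$ and $b_n=n^\theta\zeta_j$, with $\zeta_j$ and $\alpha$ as in the next proposition. A sequence $j\to\infty$ is *tame* if, for a constant $C$,
$$\zeta_i\le C2^{\alpha(j-i)}\zeta_j\qquad(0\le i\le j).$$
Then $b_n\ge cn^{\theta-\alpha}$. We always pass to a subsequence along which the limits of Section 5 exist, as well as $\beta_m=\lim\zeta_{j-m}/\zeta_j$ for all $m\in\mathbb Z$.

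**Proposition 8.** *In the setting of Theorem 1 there are $\zeta_j>0$, $\alpha\in(0,\theta)$, $\Lambda\ge2$ and $i_0\ge0$, with $\zeta_{j+1}\le2\zeta_j$ and $\limsup j^{-1}\log\zeta_j\ge0$, such that along every tame sequence:*

*(a) (E) holds.*

*(b) The event $\{\operatorname{diam}(\Gamma;\rho_A)\le\Lambda\beta_{k+i_0}\ell\}$ is likely at level $k$, for every $k\ge0$.*

*(c) If $cD\le\rho_U\le cD_U$ for all $U$, then $c/\Lambda\le\beta_m\le\Lambda c$ for all $m\in\mathbb Z$.*

### Proof for sewn graphs with $\gamma\le\sqrt2$

Take $b_n=\|Y_n\|_q$ and $0<\alpha<\theta-1/q$. The conditions on $\zeta_j$ follow from subadditivity and (H3).

(a) Consider the dyadic blocks of $2^{-m}n$ tiles in a fixed rescaled time window. The maximum of their internal diameters has $L^q$ norm $O(b_n2^{-m(\theta-\alpha-1/q)})$. This is summable in $m$. Dyadic chaining gives (E), with $T=I$.

(b) Zoom by $k$. Choose $i_0$ and $N$ so that, with probability at least $1-\delta_1/2$, we have $\ell\ge1/N$ and $\eta^{-1}(\Gamma)\subset[-N,N]$, and all dyadic intervals of length $2^{-i_0}$ in this window have images of diameter less than $1/2$.

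On this event, $\operatorname{diam}(\Gamma;\rho_A)$ is at most the sum of the limiting internal diameters of these intervals. Each has $L^q$ norm at most $\beta_{k+i_0}$. Apply Markov's inequality and (Z).

(c) Fatou's lemma gives $\beta_m\ge c\|D(\eta(0),\eta(1))\|_q$.

For the upper bound, fix $K=2^i$ with $3K^{1/q-\theta+\alpha}\le1/2$. Split the first $n'=2^{-m}n$ tiles into $K$ equal blocks. Let $Y'$ and $Y''$ be the largest and second largest internal diameters of the blocks. By independence,
$$\|Y'\|_q\le K^{1/q}b_{n'/K},\qquad\|Y''\|_{2q}\le K^{1/q}b_{n'/K}.$$

The interior of $\eta([0,1])$ is connected, and its preimage lies in $(0,1)$. So the bound $\rho_U\le cD_U$ gives a constant $\Lambda_1=\Lambda_1(K,q,\gamma)$ with the following property. For every $\epsilon>0$ and large $n$, on an event $G$ of probability at least $1-K^{-2q}$, there is one vertex in each block such that these vertices are at mutual distance at most $(\Lambda_1c+\epsilon)2^{-m\theta}b_n$ within the $n'$ tiles.

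Off $G$, bound $Y_{n'}$ by the sum of the block diameters. In both cases
$$Y_{n'}\le(\Lambda_1c+\epsilon)2^{-m\theta}b_n+2Y'+KY''\mathbf 1_{G^c}.$$
Hölder's inequality now gives
$$\beta_m\le\Lambda_1c+3K^{1/q-\theta}\beta_{m+i}.$$
By tameness, $\beta_m=O(2^{\alpha m})$ as $m\to\infty$. Iterating gives $\beta_m\le2\Lambda_1c$. ∎

### Proof for the mated-CRT map

Couple the maps so that $W^n=Z$. The vertices are then the cells $\eta([i/n,(i+1)/n])$. We use two further facts, which hold a.s., uniformly on compact sets avoiding $o$:

- cells have $D$-diameter at most $n^{-\theta+o(1)}$ [GS];
- $D$-balls of radius $s$ have quantum area at most $s^{d_\gamma-o(1)}$ [AFS].

Hence a $D$-ball of radius $n^{-\theta}$ meets $n^{o(1)}$ cells.

Let $\mathcal N_U(z,w)$ be the least number of curve segments in $U$, each of duration at most $1/n$, that form an intersecting chain from $z$ to $w$. By (F3), this is a local function of $\omega$. It is at most one plus the graph distance through cells contained in $U$. By (F2), the graph distance through cells meeting $U$ is at most $C_\gamma\mathcal N_U$.

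Let $\zeta_j$ be the least $\zeta$ such that
$$\mathbb P\big(o\notin\overline B_{11},\ \operatorname{diam}(\Gamma;\mathcal N_{A'})>\zeta n^\theta\ell\big)\le\delta_1.$$
Halving segments gives $\zeta_{j+1}\le2\zeta_j$. The cell diameter bound gives $\zeta_j\ge2^{-o(j)}$. By (Z), for $0\le k\le j$ the event
$$\operatorname{diam}(\Gamma;\mathcal N_{A'})\le(\zeta_{j-k}/\zeta_j)\,b_n\ell\tag{7}$$
is likely at level $k$.

(a) Work near a compact set avoiding $o$. Apply Lemma 4 to (7) for all $N_0\le N\le j/3$. Its conclusions hold simultaneously with probability tending to one as $N_0\to\infty$, uniformly in $j$. Let $\Gamma_N(z)$ be the circle of a resulting good square containing $z$. Fix an integer $K_1>2C_0/c_0$.

Suppose $|z'-z|\le100^{-C_0N}$. Take a $D$-geodesic from $z'$ to the circle of radius $20\cdot100^{-c_0N}$ about $z'$. By Hölder continuity its length is $O(e^{-c'N})$, where $c'>0$ depends only on $\gamma$.

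Cover this geodesic by the good squares for $K_1N$. The resulting chain of circles meets both $\Gamma_N(z)$ and $\Gamma_{N+1}(z')$. By (7) and tameness, the union of these two circles has $\mathcal N$-diameter
$$O(b_n4^{\alpha K_1N}e^{-c'N}).$$
For small $\alpha$ this is summable in $N$, and the bound applies up to $N_1=\lfloor j/(3K_1)\rfloor$.

Finally, a geodesic from $z$ to $\Gamma_{N_1}(z)$ has length $O(n^{-c''})$ for some $c''\in(0,\theta)$ independent of $\alpha$. It meets at most $n^{\theta-c''+o(1)}$ cells, which is $o(b_n)$ if $\alpha<c''$.

All these connections stay within distance $O(100^{-c_0N_0})+o(1)$ of $z$. This proves (E) away from time $0$. Stationarity of the graph gives equicontinuity of $d_n$ at time $0$.

(b) Zoom by $k$, pass to the limit in the definition of $\zeta_{j-k}$, and apply (Z). This gives (b) with $i_0=0$.

(c) Zoom by $m$. By (E) and the hypothesis, $\operatorname{diam}(\Gamma;\mathcal N_{A'})/(2^{-m\theta}b_n\ell)$ lies asymptotically between $c\operatorname{diam}(\Gamma;D)/(C_\gamma\ell)$ and $c\Delta/\ell$. These are $c$ times positive finite variables whose laws do not depend on $m$. The defining quantile of the ratio is $\zeta_{j-m}/\zeta_j$, so (c) follows. ∎

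## 7. Proof of Theorem 1

Let $\mathcal L$ be the compact family of laws of $(Z,cD(\eta(\cdot),\eta(\cdot)))$, for $c\in[1/\Lambda,\Lambda]$.

There are $\kappa,\delta_2>0$ with the following property. Suppose $Z$ has its Brownian law, and the law of $(Z,d')$ is within Prokhorov distance $\delta_2$ of $\mathcal L$. Then, with probability at least $1-\delta_1$,
$$d'(s,t)\ge\kappa\Delta\quad\text{whenever }\eta(s),\eta(t)\in\overline B_{10}\text{ and }|\eta(s)-\eta(t)|\ge1.\tag{8}$$
Indeed, for small $\kappa$ this holds on $\mathcal L$ with room to spare. Since $\omega$ is a fixed measurable function of $Z$ and independent randomness, convergence in law of $(Z,d')$ implies that of $(\omega,d')$.

Fix $m_0$ with $\Lambda^3\le2^{\alpha m_0}$. Call $j\ge m_0$ *regular* if:

- $\Lambda^{-3}\le\zeta_{j+m}/\zeta_j\le\Lambda^3$ for all $|m|\le m_0$; and
- the law of $(W^n,d_n)$, with $n=2^j$, is within $\delta_2$ of $\mathcal L$.

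**Claim A.** *Suppose that along a tame sequence the set $\{k:\beta_k\le H\}$ is thick for some $H$. Then $d_\infty=cD(\eta(\cdot),\eta(\cdot))$ with $c\in[1/\Lambda,\Lambda]$. For each fixed $m\in\mathbb Z$, the index $j+m$ is eventually regular.*

Proposition 8(b) and Lemma 5(a) give $\rho_U\le\Lambda HD_U$. Theorem 3 then gives $cD\le\rho_U\le cD_U$. Since $\beta_0=1$, the claim follows from Propositions 7 and 8(c) and scale invariance.

**Claim B.** *Suppose that along a tame sequence, $j-k$ is eventually regular for each $k\ge1$. Then the hypothesis of Claim A holds.*

Zoom by $k$ and apply (8) and (Z), using $\rho_U\ge d_\infty$. We find that the event
$$\{\rho_\Pi(u,v)\ge\kappa\beta_k\Delta\text{ for all crossings}\}$$
is likely at level $k$. If $\{k:\beta_k>H\}$ were thick for every $H$, Lemma 5(b) with $c=0$ would give $\rho_U\ge\kappa HD$ for every $H$. This contradicts (P1).

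**All large $j$ are regular.** For each $l$, the sequence $2^{j/l}\zeta_j$ is unbounded. Choosing record indices gives $i_l\to\infty$ with
$$\zeta_i\le2^{(i_l-i)/l}\zeta_{i_l}\qquad(i\le i_l).$$
This sequence is tame and has $\beta_k\le1$ for $k\ge0$. By Claim A, each $i_l+m$ is eventually regular.

Suppose there are infinitely many irregular indices, and let $j_l$ be the first one after $i_l$. Then $j_l-i_l\to\infty$. Regularity on $[i_l,j_l)$ gives $\zeta_i\le\Lambda^32^{\alpha(j_l-i)}\zeta_{j_l}$ on that interval. Together with the choice of $i_l$, this shows that $(j_l)$ is tame. Claims B and A make $j_l$ regular along a subsequence, which is a contradiction.

**Convergence.** Now every sequence $j\to\infty$ is tame and satisfies Claim B. So $(W^n,d_n)$ is tight along powers of two, and all its limits lie in $\mathcal L$.

For general $n$, write $n=t2^j$ with $t\in[1,2)$ and put $b_n=t^\theta b_{2^j}$. Scale invariance gives the same conclusion. For large $n$, define $a_n$ by
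$$\mathbb Ee^{-d(0,n)/a_n}=\mathbb Ee^{-D(\eta(0),\eta(1))}.$$
Along any subsequence whose limit has constant $c$, we have $a_n/b_n\to c$. This proves the asserted convergence. Scale invariance then gives $a_{\lfloor tn\rfloor}/a_n\to t^\theta$.

A graph path from tile $0$ that leaves a large rescaled time window must cross a large annulus about $o$. The bound $\rho_U\ge cD$ and properness of $D$ therefore confine bounded rescaled balls to bounded time windows, with high probability. Tile diameters are negligible by (H2). So the time parametrizations give correspondences of vanishing distortion that also couple the measures. This gives local Gromov–Hausdorff–Prokhorov convergence. ∎

## 8. Proof of Theorem 2

Let $n$ now denote the number of steps. Up to one edge, the finite map is the sewn graph of $n$ tiles conditioned on the event $\mathcal E_n$ that the walk joins prescribed endpoints within the quadrant [GHS, KMSW].

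The conditioned walk converges to the Brownian excursion in the quadrant [DuW]. This excursion encodes the unit-area quantum sphere with an independent space-filling SLE [MS3]. Away from its marked points, the fields of this sphere are locally absolutely continuous with respect to $\mathbb M$.

Put $p=4/\gamma^2$. The walk and its reversal each stay in the quadrant for $m$ steps with probability $O(m^{-p/2})$. Also $\mathbb P(\mathcal E_n)\ge cn^{-p-1}$ for the admissible values of $n$ [DeW]. A sum of $m$ steps takes any given value with probability $O(1/m)$.

Apply these bounds to the first $m$ steps, the last $m$ steps, and the steps in $[m,2m)$. For any event $G$ depending only on the tiles in $[2m,n-2m)$, we get
$$\mathbb P(G\mid\mathcal E_n)\le C(n/m)^{p+1}\,\mathbb P(G).\tag{9}$$
For arbitrary events, the same bound holds with $m=1$.

**Equicontinuity.** Here (H2) holds for every $q$. So Sections 6–7 give $\|Y_l\|_q\le C_qa_n(l/n)^{\theta/2}$ for dyadic $l\le n$.

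Consider a dyadic block of length $l$ that is either a single tile or at distance at least $l$ from both ends. By (9), the conditional probability that its internal diameter exceeds $a_n(l/n)^{\theta/4}$ is $O((l/n)^{q\theta/4-p-1})$. For large $q$, the sum over all such blocks with $l\le\delta n$ tends to $0$ with $\delta$.

Every interval is a union of such blocks, with boundedly many of each length. This gives (E) on all of $[0,1]$. The subsequential limits $\rho_U$ satisfy (P1) and (P2) as before.

**Identification.** Take the kernels $\Phi$ of Section 5 for the unconditioned model, with normalization $a_n$. For that model we proved $D\le\rho_U\le D_U$.

Consider a locally chosen chart in $U$ with a triple $(I,I',T)$. Suppose that $\operatorname{int}T\supset\eta^{-1}(\overline V)$, and that the interiors of $I,I'$ contain preimages of $z,w\in V$. Then the marginal of $\Phi(\text{code})$ for $X(I,I';T)$ is a.s. supported in
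$$\big[\,D_U(\eta(I),\eta(I'))\wedge D(\eta(I),\partial U),\ \ D_V(z,w)\,\big].$$
This is a statement about local fields. By absolute continuity it also holds on the sphere.

In the unconditioned limit, $X$ a.s. lies in the support of $\Phi(\text{code})$, for a.e. valid chart. For charts inside $(0,1)$, this concerns only increments and distances away from the ends. By (9) it therefore also holds in the conditioned limit.

Hence, on the sphere,
$$D_U(z,w)\wedge D(z,\partial U)\le\rho_U(z,w)\le D_U(z,w).$$
Subdividing the paths in (P2) improves the lower bound to $D(z,w)$. Removing small discs about the marked points, as in Proposition 7, gives $d_\infty=D(\eta(\cdot),\eta(\cdot))$ on $[0,1]^2$.

The tiles create i.i.d. numbers of new vertices, with exponential tails. The law of large numbers survives conditioning on an event of polynomial probability. So uniform time corresponds asymptotically to the uniform measure on vertices, and the theorem follows. ∎
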